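\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hG}{\widehat G}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title{A Hardness Theorem for Steepest Ascent, Tabu Search and Other Best-Move Heuristics in Mean-Field Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the maximization of a mixed $p$-spin Hamiltonian over the hypercube $\{-1,1\}^N$. No efficient algorithm is known to exceed an explicit energy level $\ALG$, which can lie strictly below the true maximum. The known obstructions at this level require a stable dependence of the output on the disorder. They do not apply to the standard heuristics of combinatorial optimization, which repeatedly select the best of many candidate moves. We prove that these heuristics obey the same threshold. An algorithm that makes $T$ adaptive selections, each among $K$ candidates, cannot exceed $\ALG$ when $\log K=o(N)$ and $T\log K=o(N^2)$. This covers $o(N^2/\log N)$ moves of steepest ascent or tabu search, as well as exhaustive search over neighborhoods of subexponential size. The theorem holds for every decision tree with convex cells, and for odd as well as even mixtures.
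\end{abstract}

\begin{IEEEkeywords}
Algorithmic Threshold, Decision Trees, Local Search, Log-Concavity, Martingales, Spin Glasses, Stochastic Localization.
\end{IEEEkeywords}

\section{Introduction}

Mean-field spin glasses are the reference model for non-convex optimization with random data. Their Hamiltonian is the random polynomial
\begin{equation}\label{eq-H}
H(\sigma)=\sum_{p=2}^{\bar p}\frac{c_p}{N^{(p-1)/2}}\ip{G_p}{\sigma^{\otimes p}},\qquad \sigma\in\Sigma_N=\{-1,1\}^N,
\end{equation}
where the tensors $G_p\in(\RR^N)^{\otimes p}$ have independent standard Gaussian entries. The disorder $G=(G_2,\dots,G_{\bar p})$ is thus a standard Gaussian vector of the Euclidean space $\cH=\bigoplus_p(\RR^N)^{\otimes p}$, and $H(\sigma)$ is a linear form in $G$.

The maximum of $H/N$ converges to a constant $\OPT$ given by the Parisi formula. Message passing algorithms reach a second constant $\ALG\le\OPT$, given by a relaxation of that formula \cite{subag,montanari,ams}. It is conjectured that no efficient algorithm does better \cite{hs}. Huang and Sellke \cite{hs} proved this, for even mixtures, for algorithms that are Lipschitz functions of $G$. Examples are gradient ascent and Langevin dynamics run for a bounded time.

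The heuristics commonly used on the hypercube are of another kind. Steepest ascent compares all the neighbors of the current configuration, moves to the best one, and repeats this thousands of times. Each move is a discontinuous function of $G$, and one modified move can alter the rest of the trajectory. Whether such methods can exceed $\ALG$ is the question addressed here.

We answer it in a general model. A \emph{convex query} is a partition of $\cH$ into at most $K$ convex Borel sets, called cells. Its answer is the cell that contains $G$. The basic example is a \emph{selection}: given configurations $x_1,\dots,x_K$ and real numbers $w_1,\dots,w_K$, it returns
\begin{equation}\label{eq-select}
\text{the smallest index $\ell$ that maximizes } H(x_\ell)+w_\ell .
\end{equation}
Its cells are intersections of half-spaces. Our main result, Theorem~\ref{th-main}, states that $T$ adaptive convex queries cannot produce an energy above $\ALG$ if $\log K=o(N)$ and $T\log K=o(N^2)$. Computation between queries is unrestricted.

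\subsection*{Algorithmic contexts.}
The following methods access $G$ only through selections.
\begin{itemize}
\item \emph{Best single flip.} Steepest ascent, tabu search \cite{glover} and Kernighan--Lin passes \cite{kl} flip the best spin of an admissible set that depends on the past. Here $K\le N+1$. Aspiration rules and returns to the best configuration of a pass use further selections.
\item \emph{Large neighborhoods.} Moving to the best configuration within Hamming distance $r$ is a selection with $K\le(N+1)^r$. Optimizing exactly over a block of $r$ spins is a selection with $K=2^r$.
\item \emph{Monte Carlo methods.} Resampling a block of $r$ spins at inverse temperature $\beta$ is a selection with $K=2^r$, in which the $\beta w_\ell$ are independent Gumbel variables. A Metropolis step and a replica exchange are convex queries with $K=2$.
\end{itemize}

\subsection*{About earlier work.}
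Apart from \cite{hs}, the overlap gap property has been used to keep message passing, low-degree polynomials and shallow circuits away from $\OPT$ in pure even models \cite{gj,gjw,hs2}. For pure spherical models, Sellke \cite{sellke} obtained the exact threshold for polynomials of constant degree. All these arguments rest on stability under perturbations of the disorder. Discontinuous algorithms such as Glauber dynamics are mentioned in \cite{hs} as a case in which the required property might hold, but it is not established there.

Lower bounds without stability are known for the continuous random energy model \cite{abm} and for eigenvector computation from matrix--vector products \cite{ser}. Mean-field equations for block-sequential updates in the quadratic model are derived in \cite{dgpz}. For steepest ascent, the evidence we know of is numerical \cite{erba,lk}. In the quadratic model it indicates termination after about $N$ moves, well inside the range treated here.

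\subsection*{Number of decisions vs number of evaluations.}
Our budget counts the decisions taken by the algorithm and not the energies it computes. One selection may inspect $e^{o(N)}$ configurations. Already for $r=\bar p$, the energies in one Hamming ball of radius $r$ determine $H$ on the whole cube. The theorem therefore cannot be obtained by bounding the number of evaluations. A bound on the number of bits received is not enough either, since $N$ bits describe a ground state. Both the amount of information and the convexity of the cells enter the proof.

\subsection*{Principle of the proof.}
We follow the martingale $\EE[G\mid\text{observations}]$. Whenever it becomes large in some direction of $\RR^N$, we add this direction to a subspace $U$, and we gradually disclose the gradient of $H$ on $U$. An information bound gives $\dim U=o(N)$. The disorder then splits into a part that was predicted before its disclosure and an innovation. The first part is uniformly small by construction. By convexity of the cells, the second part is dominated by a standard Gaussian tensor, to which a stochastic control bound applies.

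Several ingredients come from earlier work. Adding linear measurements to a protocol in order to control its posterior mean is an idea of Girish, Sinha, Tal and Wu \cite{gstw} in communication complexity. The gradual disclosure is Eldan's stochastic localization \cite{eldan}, in the form given in \cite{em}. The Gaussian domination is an adaptive version of Harg\'e's inequality \cite{harge}, obtained by completing a martingale as in \cite{el}. The control bound adapts the duality argument of \cite{ams}.

\subsection*{Organization.}
Section~\ref{sec-known} recalls the definition of the threshold. Section~\ref{sec-main} states the theorem and its consequences for local search. Section~\ref{sec-proof} contains the proof, and the Appendix contains the proofs of the auxiliary results.

\subsection*{Notations.}
We write $|\cdot|$ for Euclidean norms of vectors, matrices and tensors, $|\cdot|_1$ for the $\ell_1$ norm, and $\|\cdot\|$ for the operator norm. For a subspace $U\subset\RR^N$, $P_U$ is the orthogonal projection onto $U$ and $P_U^\perp=I-P_U$. For $\Theta\in\cH$ and $1\le r\le p$, $\Theta^{[p,r]}$ is the $N\times N^{p-1}$ matrix obtained from the component of order $p$ by taking its $r$-th index as the row index. The letter $C$ denotes constants that depend only on $c_2,\dots,c_{\bar p}$.

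\section{Known Results: The Algorithmic Threshold}\label{sec-known}

We work under the following assumption.

\paragraph*{{\bf A1}} The mixture $\xi(t)=\sum_{p=2}^{\bar p}c_p^2t^p$ is nonzero and does not depend on $N$.

\medskip
Let $\gamma\ge0$ be a step function on $[0,1)$, and let $\Phi_\gamma$ solve
\begin{equation}\label{eq-pde}
\partial_t\Phi+\tfrac12\xi''(t)\big(\partial_x^2\Phi+\gamma(t)(\partial_x\Phi)^2\big)=0,\qquad\Phi(1,x)=|x| .
\end{equation}
The solution is given on each step by the Cole--Hopf transformation. It is continuous on $[0,1]\times\RR$, it is smooth on each step for $t<1$, and $|\partial_x\Phi_\gamma|\le1$. Set
\begin{equation}\label{eq-alg}
\cP(\gamma)=\Phi_\gamma(0,0)-\frac12\int_0^1t\,\xi''(t)\gamma(t)\,dt,\qquad \ALG=\inf_{\gamma\ge0}\cP(\gamma).
\end{equation}
In \cite{ams}, the functional $\cP$ is extended by continuity in $L^1(\xi''(t)dt)$ to a larger class $\mathfrak L$ of nonnegative functions. This does not change its infimum.

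\begin{theorem}\label{th-known}
Assume {\bf A1}.
\begin{enumerate}
\item \cite{ac} $\max_{\Sigma_N}H/N$ converges to $\OPT$, the infimum of $\cP$ over nondecreasing $\gamma$.
\item \cite[Theorem 3]{ams} If the infimum of $\cP$ over $\mathfrak L$ is attained, then for every $\varepsilon>0$ there is an algorithm that evaluates $O(N)$ linear forms in $G$ and returns $\sigma\in\Sigma_N$ with $H(\sigma)\ge N(\ALG-\varepsilon)$, with probability tending to one.
\item \cite[Section 1.2]{hs} If $\xi(t)=t^p$ with $p\ge4$ even, then $\ALG<\OPT$.
\end{enumerate}
\end{theorem}

Theorem~\ref{th-known} serves to interpret our result and is not used in its proof.

\section{Main Result: The Hardness Theorem}\label{sec-main}

The algorithms under study satisfy two assumptions.

\paragraph*{{\bf A2}} The algorithm asks at most $T$ convex queries, each with at most $K\ge2$ cells, and returns $\sigma\in\Sigma_N$. Each query, and the output, is a measurable function of the previous answers and of a random seed independent of $G$.

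\paragraph*{{\bf A3}} As $N\to\infty$, we have $\log K=o(N)$ and $T\log K=o(N^2)$.

\begin{theorem}\label{th-main}
Assume {\bf A1}--{\bf A3}. Then, for every $\varepsilon>0$,
$$
\PP\big(H(\sigma)>N(\ALG+\varepsilon)\big)\xrightarrow[N\to\infty]{}0 .
$$
\end{theorem}

\begin{remark}{\em (On the value of the threshold)}
A query whose cells are parallel slabs reads a linear form in $G$ to any polynomial accuracy with $\log K=O(\log N)$. Running the algorithm of Theorem~\ref{th-known}--(2) at such an accuracy costs $T\log K=O(N\log N)$. Theorem~\ref{th-main} shows that raising this budget to $o(N^2)$ cannot take the energy beyond $\ALG$.
\end{remark}

\begin{remark}{\em (On the assumptions)}
Suppose that $\ALG<\OPT$. Convexity cannot be dropped, because $N$ unrestricted binary queries reveal a ground state. The condition $\log K=o(N)$ cannot be relaxed to $O(N)$, because one selection with $K=2^N$ also reveals a ground state. We do not know whether the order $N^2$ in {\bf A3} is optimal.
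\end{remark}

For local search, the theorem takes the following form, proved in Appendix~\ref{app-cor}.

\begin{corollary}\label{cor-search}
Assume {\bf A1}, fix $\varepsilon>0$, and start from a configuration independent of $G$. With probability tending to one, all the configurations visited have energy at most $N(\ALG+\varepsilon)$ in each of the following cases:
\begin{enumerate}
\item $o(N^2/\log N)$ moves of steepest ascent, tabu search or Kernighan--Lin search;
\item $o(N^2/(r\log N))$ moves to the best configuration within Hamming distance $r$, where $r=o(N/\log N)$;
\item $o(N^2/r)$ exact optimizations, or resamplings at arbitrary temperatures, of blocks of $r=o(N)$ spins chosen from the seed and the past trajectory;
\item steepest ascent, run until no flip increases $H$ by more than $\varepsilon_N$, where $N\varepsilon_N/\log N\to\infty$.
\end{enumerate}
In particular, for $\xi(t)=t^p$ with $p\ge4$ even, these runs miss the ground state energy by an amount of order $N$.
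\end{corollary}

\begin{remark}{\em (What is not covered)}
We do not prove that steepest ascent reaches an exact local maximum within $o(N^2/\log N)$ moves. This is the reason for the tolerance $\varepsilon_N$. The reluctant rule \cite{lk}, which selects the smallest positive gain, has non-convex cells and is not a selection.
\end{remark}

\section{Proof of Theorem \ref{th-main}}\label{sec-proof}

All the estimates below are uniform over algorithms with given $T$ and $K$. We may therefore fix the seed. After adding trivial queries, we may also assume that exactly $T$ queries are asked.

\subsection{Preliminaries}

Write $H(x)=\ip{G}{\varphi(x)}$ with $\varphi(x)=(c_pN^{-(p-1)/2}x^{\otimes p})_{p}$. Then
\begin{equation}\label{eq-kernel}
\ip{\varphi(x)}{\varphi(y)}=N\xi(\ip xy/N),\qquad x,y\in\RR^N .
\end{equation}
For a subspace $U\subset\RR^N$, let $\cL(U)\subset\cH$ be the span of the tensors $x_1\otimes\dots\otimes x_p$, $2\le p\le\bar p$, with at most one factor outside $U$. Let $\Pi_U$ be the orthogonal projection onto $\cL(U)$ and $\Pi_U^\perp=I-\Pi_U$. To compute $\Pi_Ux^{\otimes p}$, one expands $(P_Ux+P_U^\perp x)^{\otimes p}$ and keeps the terms with at most one factor $P_U^\perp x$. Note that $\cL(\{0\})=\{0\}$ and $\cL(\RR^N)=\cH$.

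The convexity of the cells is used through the following lemma.

\begin{lemma}\label{lm-bl}
Let $\nu$ be a probability measure on a Euclidean space, with density proportional to ${\bf 1}_{\cC}(g)\exp(\ip yg-\frac12\ip g{\Lambda g})$, where $\cC$ is convex and $\Lambda\succ0$.
\begin{enumerate}
\item (Brascamp--Lieb \cite{bl}) The covariance of $\nu$ is at most $\Lambda^{-1}$.
\item If $\Lambda=I$ and $\nu(\cC')>0$, the difference $\Delta$ between the means of $\nu(\cdot\mid\cC')$ and $\nu$ satisfies $\nu(\cC')\le e^{-|\Delta|^2/2}$.
\end{enumerate}
\end{lemma}

To see the second part, let $\mu$ be the mean of $\nu$. The first part, applied to all exponential tilts of $\nu$, gives $\int e^{\ip v{g-\mu}}d\nu\le e^{|v|^2/2}$. By Jensen's inequality the integral is at least $\nu(\cC')e^{\ip v\Delta}$. Take $v=\Delta$.

Next, let $u_1,\dots,u_N$ be a random orthonormal basis of $\RR^N$. Put
$$
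\cU_j=\mathrm{span}(u_1,\dots,u_j),\qquad \pi_j=\Pi_{\cU_j}-\Pi_{\cU_{j-1}} .
$$
The $\pi_j$ are mutually orthogonal projections with sum $I$. We call the basis \emph{non-anticipating} for a random element $\hG$ of $\cH$ if, for every $j$, the conditional law of $\pi_j\hG$ given $u_1,\dots,u_j,\pi_1\hG,\dots,\pi_{j-1}\hG$ is standard Gaussian on the range of $\pi_j$. The next proposition is proved in Appendix~\ref{app-control}.

\begin{proposition}\label{prop-control}
For every $\varepsilon>0$ there is $\alpha\in(0,1)$ such that, uniformly over non-anticipating bases,
$$
\PP\Big(\exists\,\sigma\in\Sigma_N\cap\cU_{\lfloor\alpha N\rfloor}:\ \ip{\hG}{\varphi(\sigma)}>N(\ALG+\varepsilon)\Big)\xrightarrow[N\to\infty]{}0 .
$$
\end{proposition}

\subsection{The exploration process}

Fix $\theta>0$. We introduce an observer who sees the answers given to the algorithm, together with some additional data. These data have no effect on the algorithm.

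The exploration has $T+1$ rounds. Each round has its own time variable $s\in[0,\infty)$ and its own independent standard Brownian motion $W$ in $\cH$. For $k\le T$, round $k$ begins with the answer to the $k$-th query. The observer maintains a subspace $U\subset\RR^N$ with successive values $\{0\}=U_0\subset U_1\subset\cdots$. We denote by $\tau_b$ the moment of the $b$-th enlargement, and we set
$$
\Pi_b=\Pi_{U_b}-\Pi_{U_{b-1}} .
$$
During a round, the observer sees the process
\begin{equation}\label{eq-obs}
dO_s=\Gamma_s^{1/2}G\,ds+dW_s,\qquad \Gamma_s=\sum_be^{s-\tau_b}\,\Pi_b ,
\end{equation}
where the sum runs over the enlargements made so far \emph{in this round}. The precision of these observations diverges. Hence $\Pi_UG$ is known exactly at the end of each round.

Let $\mu$ and $A$ be the conditional mean and covariance of $G$ given all the observations so far. At the $b$-th enlargement, the observer records
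$$
h_b=\Pi_b\,\mu(\tau_b),\qquad F_{b,p,r}=P_{U_b}^\perp h_b^{[p,r]},\qquad S_b=S_{b-1}+\sum_{p,r}F_{b,p,r}F_{b,p,r}^\top ,
$$
with $S_0=0$. Let $E_b$ be the span of the eigenvectors of $S_b$ whose eigenvalues are at least $\theta^2$. While $U=U_b$, define the \emph{running prediction}
\begin{equation}\label{eq-run}
\overline M=h_1+\dots+h_b+\Pi_U^\perp\mu .
\end{equation}
An enlargement does not change $\overline M$. Let $V_{p,r}\subset U^\perp$ be the span of the left singular vectors of $P_U^\perp\overline M^{[p,r]}$ whose singular values are at least $\theta$.

\medskip\noindent\emph{Enlargement rule.} In rounds $1,\dots,T$, as soon as $U_b+E_b+\sum_{p,r}V_{p,r}$ differs from the current space $U_b$, this sum becomes $U_{b+1}$. The rule is repeated at the same instant if necessary. Round $T+1$ has no query, and begins with a final enlargement to $U=\RR^N$.

\medskip
There are at most $N+1$ enlargements. Terms indexed by an enlargement that does not occur are taken to be zero. We have $\sum_b\Pi_b=I$. With $M=\sum_bh_b$, this gives
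\begin{equation}\label{eq-split}
G=M+\sum_b\Pi_b\big(G-\mu(\tau_b)\big).
\end{equation}

At each enlargement we choose measurably an orthonormal basis of $U_b\cap U_{b-1}^\perp$. Listing these vectors in order gives a basis $u_1,\dots,u_N$ of $\RR^N$. The output $\sigma$ is known at the final enlargement, where we take the first new vector proportional to $P_{U_{b-1}}^\perp\sigma$ if this vector is nonzero. Therefore
\begin{equation}\label{eq-d}
\sigma\in\cU_d,\qquad d=\min\big(N,\ 1+\dim(\text{$U$ at the end of round $T$})\big).
\end{equation}
The following lemma is proved in Appendix~\ref{app-post}.

\begin{lemma}\label{lm-post}
Let $\cC$ be the intersection of the cells observed so far.
\begin{enumerate}
\item Consider a round, and let $U^\circ$ be the space inherited from the previous one. At time $s$, the conditional law of $G$ is carried by $\Pi_{U^\circ}G+\cL(U^\circ)^\perp$. Its density on this affine space is proportional to
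\begin{equation}\label{eq-post}
{\bf 1}_{\cC}(g)\exp\Big(\ip{Y_s}g-\tfrac12\ip g{(\Gamma_s+\Pi_U^\perp)g}\Big),\qquad Y_s=\int_0^s\Gamma^{1/2}dO .
\end{equation}
At the end of the round, the conditional law is the standard Gaussian measure on $\Pi_UG+\cL(U)^\perp$ conditioned on $\cC$.
\item We have $\EE|M|^2\le2T\log K$.
\end{enumerate}
\end{lemma}

In particular, $\overline M$ is continuous during a round. By martingale convergence, it is also continuous at $s=\infty$. It can jump only when a query is answered.

\subsection{The main argument}

The rest of the proof has four steps.

\paragraph*{Step 1} The explored subspace is small:
\begin{equation}\label{eq-step1}
\EE\,d\le1+\frac{4\bar p\,T\log K}{\theta^2}.
\end{equation}

\paragraph*{Step 2} The predicted part is small: with probability at least $1-TKe^{-\theta^2/2}$,
\begin{equation}\label{eq-step2}
\sup_{|x|=\sqrt N}|\ip M{\varphi(x)}|\le C\theta\sqrt N .
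\end{equation}

\paragraph*{Step 3} On an extension of the probability space, there are $\hG$ and $\Xi$ such that the basis $(u_j)$ is non-anticipating for $\hG$, and
\begin{equation}\label{eq-step3}
G=\hG+M-\Xi,\qquad \EE\ip\Xi{\varphi(\sigma)}^2\le N\xi(1).
\end{equation}

\paragraph*{Step 4} We choose $\theta$ of order $\sqrt N$ and apply Proposition~\ref{prop-control}.

\medskip
Two facts are used in the first two steps. Let $\mathcal F_b$ be the $\sigma$-field of the observations up to $\tau_b$, and let $M_b$ be the value of $\overline M$ at that moment. The terms of the sum in \eqref{eq-split} with index at least $b$ have zero mean given $\mathcal F_b$. Hence $\EE[\sum_{b'\ge b}h_{b'}\mid\mathcal F_b]=\Pi_{U_{b-1}}^\perp\mu(\tau_b)$, that is,
\begin{equation}\label{eq-mart}
M_b=\EE[M\mid\mathcal F_b].
\end{equation}
Next, the rule ensures that $E_b\subset U_{b+1}$, and the symmetric matrix $S_{b+1}-S_b$ vanishes on $U_{b+1}$. Consequently,
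\begin{equation}\label{eq-freeze}
S_{b+1}=S_b\ \text{ on }E_b,\qquad S_{b+1}E_b^\perp\subset E_b^\perp,\qquad E_b\subset E_{b+1}.
\end{equation}

\paragraph*{Step 1: Proof of \eqref{eq-step1}}
Let $V_{b,p,r}$ be the space $V_{p,r}$ used at the $b$-th enlargement, in rounds $1,\dots,T$. It is $\mathcal F_b$-measurable. By its definition, by \eqref{eq-mart} and by Jensen's inequality,
$$
\theta^2\,\EE\dim V_{b,p,r}\le\EE\big|P_{V_{b,p,r}}M_b^{[p,r]}\big|^2\le\EE\big|P_{V_{b,p,r}}M^{[p,r]}\big|^2 .
$$
For fixed $(p,r)$, these spaces are mutually orthogonal, since $V_{b,p,r}\subset U_b\cap U_{b-1}^\perp$. Summing gives
$$
\theta^2\,\EE\sum_{b,p,r}\dim V_{b,p,r}\le\sum_{p,r}\EE|M^{[p,r]}|^2\le\bar p\,\EE|M|^2 .
$$
The spaces $E_b$ increase by \eqref{eq-freeze}, and
$$
\theta^2\dim E_b\le\mathrm{tr}\,S_b\le\bar p\sum_{b'}|h_{b'}|^2=\bar p\,|M|^2 .
$$
At the end of round $T$, the space $U$ is contained in the sum of the $V_{b,p,r}$ and of the largest $E_b$. Lemma~\ref{lm-post}--(2) now yields \eqref{eq-step1}.

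\paragraph*{Step 2: Proof of \eqref{eq-step2}}
Just before a query, the conditional law of $G$ has the form of Lemma~\ref{lm-bl} with $\Lambda=I$. A cell that moves $\mu$ by more than $\theta$ therefore has conditional probability at most $e^{-\theta^2/2}$. Outside an event of probability $TKe^{-\theta^2/2}$, all the jumps of $\overline M$ have norm at most $\theta$. We work outside this event.

By continuity and by the enlargement rule, $\|P_U^\perp\overline M^{[p,r]}\|\le\theta$ at all times $s\in(0,\infty]$ of every round. An answer raises this norm by at most $\theta$, and an enlargement does not raise it. Thus
\begin{equation}\label{eq-inv}
\big\|P_{U_{b-1}}^\perp M_b^{[p,r]}\big\|\le2\theta\qquad\text{for all }b,p,r .
\end{equation}

We first bound $S_b$. Put $Q_{b,p}=P_{U_b}^{\otimes(p-1)}-P_{U_{b-1}}^{\otimes(p-1)}$. For fixed $p$, these are mutually orthogonal projections. On tensors of order $p$ whose $r$-th factor lies in $U_b^\perp$, the operator $\Pi_b$ acts as $Q_{b,p}$ on the other factors. Since $h_b=\Pi_bM_b$, we obtain
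$$
F_{b,p,r}=P_{U_b}^\perp M_b^{[p,r]}Q_{b,p},\qquad\text{hence}\qquad\|S_b-S_{b-1}\|\le4\bar p^2\theta^2 .
$$
By \eqref{eq-freeze}, the matrix $S_{b+1}$ agrees with $S_b$ on $E_b$, and has norm at most $\theta^2+4\bar p^2\theta^2$ on the invariant subspace $E_b^\perp$. By induction,
\begin{equation}\label{eq-S}
\|S_b\|\le(1+4\bar p^2)\,\theta^2\qquad\text{for all }b .
\end{equation}

Now let $x$ be a unit vector, fix $p$, and regard $x^{\otimes p}$ as an element of $\cH$. Then $\ip M{x^{\otimes p}}=\sum_b\ip{h_b}{\Pi_bx^{\otimes p}}$. Decompose $x=x_b^-+x_b^0+x_b^+$ along $U_{b-1}$, $U_b\cap U_{b-1}^\perp$ and $U_b^\perp$. In the expansion of $x^{\otimes p}$, the projection $\Pi_b$ keeps two kinds of terms.

The terms of the first kind have no factor $x_b^+$ and at least two factors $x_b^0$. There are at most $2^p$ of them. Their inner products with $h_b$ and with $M_b$ coincide, and are bounded by $2\theta|x_b^0|^2$ in view of \eqref{eq-inv}. Since $\sum_b|x_b^0|^2=1$, they contribute at most $2^{p+1}\theta$ in total.

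The terms of the second kind have one factor $x_b^+$, in some position $r$, and at least one factor $x_b^0$. For fixed $r$, their total contribution is $\sum_b\ip{F_{b,p,r}^\top x}{Q_{b,p}x^{\otimes(p-1)}}$. By the Cauchy--Schwarz inequality, its absolute value is at most
$$
\Big(\sum_b|F_{b,p,r}^\top x|^2\Big)^{1/2}\Big(\sum_b|Q_{b,p}x^{\otimes(p-1)}|^2\Big)^{1/2}\le\max_b\|S_b\|^{1/2}.
$$
With \eqref{eq-S}, we conclude that $|\ip M{x^{\otimes p}}|\le C\theta$. As $\varphi(\sqrt Nx)=\sqrt N(c_px^{\otimes p})_p$, this proves \eqref{eq-step2}.

\paragraph*{Step 3: Proof of \eqref{eq-step3}}
In each round, the innovation $dB_s=dO_s-\Gamma_s^{1/2}\mu_s\,ds$ is a standard Brownian motion in the observer's filtration. It\^o's formula applied to \eqref{eq-post} gives the usual filtering equation
$$
d\mu_s=A_s\Gamma_s^{1/2}dB_s
$$
(see \cite{eldan,em}). Set $R_s=\Gamma_s^{1/2}A_s\Gamma_s^{1/2}$. The set $\cC$ in \eqref{eq-post} is convex. By Lemma~\ref{lm-bl}--(1), $A_s\preceq(\Gamma_s+\Pi_U^\perp)^{-1}$ on $\cL(U^\circ)^\perp$, and therefore
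\begin{equation}\label{eq-R}
0\preceq R_s\preceq I .
\end{equation}
In the round that contains $\tau_b$, we have $\Pi_b\mu_s\to\Pi_bG$ and $\Pi_b\Gamma_s^{1/2}=e^{(s-\tau_b)/2}\Pi_b$ for $s\ge\tau_b$. Hence
\begin{equation}\label{eq-innov}
\Pi_b\big(G-\mu(\tau_b)\big)=\int_{\tau_b}^\infty e^{-(s-\tau_b)/2}\,\Pi_bR_s\,dB_s .
\end{equation}

For each round, take a further standard Brownian motion $B'$ in $\cH$, independent of everything else. By \eqref{eq-R} and L\'evy's characterization,
$$
d\widehat B_s=R_s\,dB_s+(I-R_s^2)^{1/2}dB'_s
$$
defines a standard Brownian motion in the filtration generated by the observations and the processes $B'$. Define
$$
\hG=\sum_b\int_{\tau_b}^\infty e^{-(s-\tau_b)/2}\,\Pi_b\,d\widehat B_s,\qquad
\Xi=\sum_b\int_{\tau_b}^\infty e^{-(s-\tau_b)/2}\,\Pi_b(I-R_s^2)^{1/2}dB'_s ,
$$
each integral being taken in the round of $\tau_b$. Equations \eqref{eq-split} and \eqref{eq-innov} give $G=\hG+M-\Xi$.

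Given $G$ and the processes $W$, the output $\sigma$ is fixed and $\Xi$ is a centered Gaussian vector. Since $I-R_s^2\preceq I$ and the $\Pi_b$ are mutually orthogonal, the conditional variance of $\ip\Xi v$ is at most
$$
\sum_b|\Pi_bv|^2\int_{\tau_b}^\infty e^{-(s-\tau_b)}ds=|v|^2 .
$$
Taking $v=\varphi(\sigma)$ gives the bound in \eqref{eq-step3}.

It remains to check that the basis is non-anticipating. Let $\tau$ be the stopping time at which $u_j$ is chosen, and condition on the joint past up to $\tau$. This fixes $u_1,\dots,u_j$ and $\pi_1,\dots,\pi_j$. The increments of $\widehat B$ after $\tau$ form a standard Brownian motion, and their images by $\pi_1,\dots,\pi_j$ are independent. For $l<j$, the vector $\pi_l\hG$ is a function of the past and of the image by $\pi_l$. On the other hand,
$$
\pi_j\hG=\int_\tau^\infty e^{-(s-\tau)/2}\,\pi_j\,d\widehat B_s .
$$
So $\pi_j\hG$ is conditionally standard Gaussian on the range of $\pi_j$, and conditionally independent of $\pi_1\hG,\dots,\pi_{j-1}\hG$. This completes Step 3.

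\paragraph*{Step 4: Conclusion}
Fix $\varepsilon>0$, and let $\alpha$ be given by Proposition~\ref{prop-control}. Take $\theta=\varepsilon\sqrt N/C$, where $C$ is the constant in \eqref{eq-step2}. Under {\bf A3}, we have $T=o(N^2)$ and $K=e^{o(N)}$, so $TKe^{-\theta^2/2}\to0$. Moreover, $\EE\,d=o(N)$ by \eqref{eq-step1}. By \eqref{eq-d} and Markov's inequality, $\sigma\in\cU_{\lfloor\alpha N\rfloor}$ with probability tending to one. Now
$$
H(\sigma)=\ip{\hG}{\varphi(\sigma)}+\ip M{\varphi(\sigma)}-\ip\Xi{\varphi(\sigma)} .
$$
With probability tending to one, the three terms are at most $N(\ALG+\varepsilon)$, $\varepsilon N$ and $\varepsilon N$, by Proposition~\ref{prop-control}, \eqref{eq-step2} and \eqref{eq-step3} respectively. Since $\varepsilon$ is arbitrary, Theorem~\ref{th-main} follows.

\appendices

\section{Proof of Proposition \ref{prop-control}}\label{app-control}

For fixed $v\in\cH$, the partial products of the variables $\exp(\ip{\pi_j\hG}v-\frac12|\pi_jv|^2)$ form a martingale with mean one. Hence $\EE e^{\ip{\hG}v}=e^{|v|^2/2}$, and $\hG$ is standard Gaussian on $\cH$. Put $\widehat H(x)=\ip{\hG}{\varphi(x)}$. By the usual net argument, a standard Gaussian tensor of fixed order is at most $C\sqrt N$ on all products of unit vectors, with probability tending to one. On this event,
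\begin{equation}\label{eq-lip}
|\widehat H(x)-\widehat H(y)|\le C\sqrt N\,|x-y|\qquad\text{for }|x|,|y|\le\sqrt N .
\end{equation}

Choose a step function $\gamma\ge0$ with $\cP(\gamma)\le\ALG+\varepsilon/4$. Let $n=\lfloor\alpha N\rfloor$, where $\alpha$ is chosen below. Fix a deterministic unit vector $a\in\RR^n$, and set
$$
m_j=\sqrt N\sum_{l\le j}a_lu_l,\qquad q_j=\sum_{l\le j}a_l^2,\qquad \delta_j=\xi'(q_j)-\xi'(q_{j-1}),\qquad x=m_n .
$$
We bound $\widehat H(x)$ with an exponentially small failure probability, and then take a union bound over $a$.

\medskip\noindent\emph{Linearization.}
Let $\varphi'$ be the differential of $\varphi$. For $j\le n$, we have $\Pi_{\cU_j}\varphi(x)=\varphi(m_j)+\varphi'(m_j)(x-m_j)$. Therefore
$$
\pi_j\varphi(x)=\rho_j+D_jP_{\cU_j}^\perp x,\qquad \rho_j=\pi_j\varphi(m_j),\qquad D_j=\varphi'(m_j)-\varphi'(m_{j-1}),
$$
and $\pi_j\varphi(x)=0$ for $j>n$. The two summands are orthogonal, so $\sum_j|\rho_j|^2\le|\varphi(x)|^2=N\xi(1)$. The operator $D_j$ maps $\cU_j^\perp$ into the range of $\pi_j$. Differentiating \eqref{eq-kernel} shows that $|D_jw|^2=\delta_j|w|^2$ for $w\in\cU_j^\perp$.

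Let $g_1,\dots,g_n$ be standard Gaussian vectors of $\RR^N$, independent of each other and of everything else. Set
$$
z_j=P_{\cU_j}^\perp D_j^\top\hG+\sqrt{\delta_j}\,P_{\cU_j}g_j .
$$
Given $u_1,\dots,u_j$ and $(\pi_l\hG,g_l)_{l<j}$, the vectors $m_j$ and $\rho_j$ are fixed and $z_j$ has law $\mathcal N(0,\delta_jI_N)$. Moreover,
\begin{equation}\label{eq-lin}
\widehat H(x)=\Big\langle\sum_{j\le n}z_j,\,x\Big\rangle+J_1,\qquad J_1=\sum_{j\le n}\Big(\ip{\hG}{\rho_j}-\sqrt{\delta_j}\,\ip{g_j}{m_j}\Big).
\end{equation}
The sum $J_1$ has centered, conditionally Gaussian increments. Their conditional variances add up to at most $N(\xi(1)+\xi'(1))$.

\medskip\noindent\emph{The control bound.}
Interpolate the partial sums of the $z_j$ by independent Brownian bridges in the clock $\xi'$. This gives a continuous Gaussian process $Z$ on $[0,1]$, with independent increments and covariance $\xi'(t)I_N$, such that $Z(q_j)=z_1+\dots+z_j$. Put $m(t)=m_j$ for $t\in[q_{j-1},q_j)$. The increments of $Z$ after time $t$ are independent of the past of $(Z,m)$. Furthermore,
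\begin{equation}\label{eq-m}
\ip{m(t)}x=|m(t)|^2\ge Nt .
\end{equation}
Let $X(t)=Z(t)+\int_0^t\xi''\gamma\,m$, and let $f(t)\in[-1,1]^N$ have coordinates $\partial_x\Phi_\gamma(t,X_i(t))$. Apply It\^o's formula to $\sum_i\Phi_\gamma(t,X_i(t))$ and let $t\uparrow1$. By \eqref{eq-pde},
$$
|X(1)|_1=N\Phi_\gamma(0,0)+\int_0^1\xi''\gamma\Big(\ip fm-\frac{|f|^2}2\Big)dt+J_2\le N\Phi_\gamma(0,0)+\frac12\int_0^1\xi''\gamma\,|m|^2dt+J_2 .
$$
Here $J_2=\int_0^1\ip f{dZ}$ has quadratic variation at most $N\xi'(1)$. If $\sigma\in\Sigma_N$ and $|\sigma-x|\le\eta\sqrt N$, then $\ip{X(1)}x\le|X(1)|_1+\eta\sqrt N|X(1)|$. Using \eqref{eq-m}, we obtain in that case
\begin{equation}\label{eq-control}
\ip{Z(1)}x=\ip{X(1)}x-\int_0^1\xi''\gamma\,|m|^2dt\le N\cP(\gamma)+J_2+\eta\sqrt N\,|X(1)| .
\end{equation}

\medskip\noindent\emph{Union bound.}
There are constants $c,C_1>0$, depending only on $\xi$, $\gamma$ and $\varepsilon$, such that
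$$
J_1+J_2\le\varepsilon N/4\qquad\text{and}\qquad|X(1)|\le C_1\sqrt N
$$
outside an event of probability $3e^{-cN}$. This follows from the exponential martingale inequality and from the Gaussian law of $Z(1)$. Choose $\eta\in(0,1)$ with $(C+C_1)\eta\le\varepsilon/2$, where $C$ is the constant in \eqref{eq-lip}. Then choose $\alpha\in(0,1)$ with $\alpha\log(3/\eta)\le c/2$.

The unit sphere of $\RR^n$ has an $\eta$-net with at most $(3/\eta)^n\le e^{cN/2}$ points. With probability tending to one, the two bounds above hold for all $a$ in this net. Every $\sigma\in\Sigma_N\cap\cU_n$ is within $\eta\sqrt N$ of one of the corresponding points $x$. Combining \eqref{eq-lip}, \eqref{eq-lin} and \eqref{eq-control} gives $\widehat H(\sigma)\le N(\ALG+\varepsilon)$.

\section{Proof of Lemma \ref{lm-post}}\label{app-post}

There are at most $K^T$ possible answer sequences. For each of them, consider the \emph{forced run}, in which these answers are imposed whatever the value of $G$. In a forced run, the observer sees \eqref{eq-obs}, computes $\mu$ from formula \eqref{eq-post}, and applies the same enlargement rule. If $\cC$ has measure zero in the affine space inherited at the start of a round, the run stops and all later $h_b$ are zero.

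A forced run has the following property:
\begin{quote}
$(\ast)$ Given the observations up to $\tau_b$ and $\Pi_{U_{b-1}}G$, the vector $\Pi_{U_{b-1}}^\perp G$ is standard Gaussian on $\cL(U_{b-1})^\perp$. The same holds at the end of each round, with the current space $U$ in place of $U_{b-1}$.
\end{quote}
This follows by induction on $b$. Nothing observed before $\tau_1$ depends on $G$. The space $U_b$ is determined at $\tau_b$, so conditioning further on $\Pi_bG$ leaves $\Pi_{U_b}^\perp G$ standard Gaussian. From then until $\tau_{b+1}$, the run depends only on the past, on $\Pi_{U_b}G$ and on independent Brownian increments.

Consider a round of a forced run. By $(\ast)$, the prior at its start is standard Gaussian on $\Pi_{U^\circ}G+\cL(U^\circ)^\perp$. By Girsanov's theorem, the likelihood of \eqref{eq-obs} is $\exp(\ip{Y_s}g-\frac12\ip g{(\int_0^s\Gamma)g})$. On $\cL(U^\circ)^\perp$ we have $I+\int_0^s\Gamma=\Gamma_s+\Pi_U^\perp$. So, in a forced run, the conditional laws of $G$ are those of the lemma without the conditioning on $\cC$.

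The first $k$ true answers equal the forced ones exactly when $G$ lies in the intersection $\cC$ of the corresponding cells. On this event, the true run and the forced run coincide up to the end of round $k$, and almost surely they do not stop. Conditioning on the true answers thus amounts to conditioning on $\cC$. This proves the first part.

For the second part, note that $h_b$ is determined at $\tau_b$ and lies in the range of $\Pi_b$. Applying $(\ast)$ successively shows that, in each forced run,
$$
\EE\prod_b\exp\big(\ip{h_b}G-\tfrac12|h_b|^2\big)=1 .
$$
The true run always coincides with one of the forced runs. In the true run, therefore,
$$
\EE\exp\big(\ip MG-\tfrac12|M|^2\big)\le K^T .
$$
In the true run we also have $\EE\ip{h_b}G=\EE\ip{h_b}{\mu(\tau_b)}=\EE|h_b|^2$, so that $\EE\ip MG=\EE|M|^2$. Jensen's inequality gives $\frac12\EE|M|^2\le T\log K$.

\section{Proof of Corollary \ref{cor-search}}\label{app-cor}

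After each move, compare the current configuration with the best one seen so far, and return the best one at the end. This adds one selection with two candidates per move. It is therefore enough to verify {\bf A3}.

In the first three cases, each move uses a bounded number of selections \eqref{eq-select}. One may take $K=N+1$, $K=(N+1)^r$ and $K=2^r$ respectively. The stated bounds on $r$ and on the number of moves give {\bf A3}.

In the fourth case, a union bound gives $\max_{\Sigma_N}|H|\le CN$ with probability tending to one. On this event, the run makes at most $2CN/\varepsilon_N=o(N^2/\log N)$ moves. The stopping test is a selection in which the current configuration receives the offset $w=\varepsilon_N$. Theorem~\ref{th-main} applies to the run truncated after that number of moves, which completes the proof.

\end{document}
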